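\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbf C}
\newcommand{\D}{\mathbf D}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathbf P}
\newcommand{\CG}{\mathcal G}
\newcommand{\CV}{\mathcal V}
\newcommand{\CL}{\mathcal L}
\newcommand{\FN}{\mathfrak N}
\newcommand{\Fd}{\mathfrak d}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\step}[2]{\smallskip\noindent{\it Step #1. #2.}}

\begin{document}

\title[The chemical distance metric for $\CLE_\kappa$, $\kappa\in(8/3,4\rbrack$]{Convergence and conformal covariance of the chemical distance metric for all simple conformal loop ensembles}
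\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Upsilon$ be the carpet of a $\CLE_\kappa$ with $\kappa\in(8/3,4]$, and let $\Fd_\eps(z,w)$ be the infimum of the area of the $\eps$-neighborhood of a path in $\Upsilon$ from $z$ to $w$. We prove that there is an exponent $\theta\in(1,2)$ such that $\eps^{\theta-2}\Fd_\eps$ converges in probability to a conformally covariant length metric. When the domain is bounded by a $\CLE_\kappa$ loop, the convergence is uniform up to the boundary and the limit is geodesic. At the critical value $\kappa=4$ even tightness was open. For $\kappa<4$, where tightness is due to Miller and uniqueness to Miller and Tian, we add the exact power-law normalization and the conformal covariance. The proof is based on the Brownian loop soup and is the same for all $\kappa$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

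\section{Introduction}

\subsection{Overview}
For $\kappa\in(8/3,4]$, the conformal loop ensemble $\CLE_\kappa$ \cite{S,SW} in a simply connected domain is a random family of disjoint simple loops. Its carpet $\Upsilon$ is the set of points in the closure of the domain which no loop surrounds. Carpets are continuum models of critical clusters, so one expects them to carry an analog of the graph distance in a cluster. Miller \cite{M} proposed the approximations
\[
\Fd_\eps(z,w)=\inf\{\FN_\eps(P): P\text{ a path in $\Upsilon$ from $z$ to $w$}\},
\]
where $\FN_\eps(A)$ is the area of the $\eps$-neighborhood of $A$. For $\kappa<4$ he showed that, after division by a median $\Fm_\eps$, they are tight and have geodesic metrics as subsequential limits. He conjectured that the limit is unique and conformally covariant, and that it is the scaling limit of lattice chemical distances.

Miller and Tian \cite{MT} proved, again for $\kappa<4$, that the subsequential limits are determined by the carpet, are unique up to a constant, and are scale covariant. They defer conformal covariance to a future paper. They leave $\kappa=4$ open, pointing out that the tightness argument of \cite{M} does not apply there and that the four-arm exponent equals $2$. In this article we treat the whole range $(8/3,4]$.

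\subsection{Main results}
Our first theorem is in the setting of \cite[Theorem~1.1]{M}.

\begin{theorem}\label{thm:main}
For each $\kappa\in(8/3,4]$ there is $\theta\in(1,2)$ such that the following holds. Let $\CL$ be the loop surrounding $0$ in a $\CLE_\kappa$ in the unit disk $\D$. Given $\CL$, let $\Upsilon$ be the carpet of a $\CLE_\kappa$ in the domain bounded by $\CL$.
\begin{enumerate}[(i)]
\item As $\eps\to0$, $\eps^{\theta-2}\Fd_\eps$ converges in probability, uniformly on $\Upsilon\times\Upsilon$, to a geodesic metric $\Fd$. This metric is determined by $\Upsilon$ and induces the Euclidean topology.
\item If $\Fm_\eps$ is the median of $\sup_{z,w\in\CL}\Fd_\eps(z,w)$, then $\eps^{\theta-2}\Fm_\eps$ converges to a constant in $(0,\infty)$. In particular, $\Fm_\eps^{-1}\Fd_\eps$ converges in probability.
\item For each $\alpha<\theta$ there is a.s.\ a $C<\infty$ such that $\Fd(z,w)\le C\operatorname{diam}(P)^\alpha$ for every path $P$ in $\Upsilon$ with endpoints $z,w$.
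\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:cov}
Let $\kappa$ and $\theta$ be as above, and let $\Upsilon$ be the carpet of a $\CLE_\kappa$ in a simply connected domain $D\ne\C$. There is a length metric $\Fd_D$ on $\Upsilon\cap D$, determined by $\Upsilon$ and inducing the Euclidean topology, with the following properties.
\begin{enumerate}[(i)]
\item For each compact $K\subset D$ there is a random $r>0$ such that $\eps^{\theta-2}\Fd_\eps\to\Fd_D$ in probability, uniformly over $z,w\in\Upsilon\cap K$ with $|z-w|\le r$.
\item If $\varphi\colon D\to D'$ is conformal, then a.s.\ the metric of $\varphi(\Upsilon)$ satisfies
\[
\Fd_{D'}(\varphi(z),\varphi(w))=\inf_P\int|\varphi'(P(t))|^\theta\,dt\qquad\text{for all }z,w\in\Upsilon\cap D,
\]
the infimum being over paths in $\Upsilon\cap D$ from $z$ to $w$ parameterized by $\Fd_D$-length.
\end{enumerate}
\end{theorem}

These theorems give the existence, uniqueness and conformal covariance of the limit conjectured in \cite{M}, and extend them to $\kappa=4$. We do not prove the part of the conjecture concerning lattice models, and we do not compute $\theta$. The Euclidean H\"older continuity proved in \cite{M} for $\kappa<4$ is not claimed at $\kappa=4$; Theorem~\ref{thm:main}(iii) takes its place.

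\subsection{Outline and proof strategy}
We realize the carpet through the Brownian loop soup and study paths which avoid every Brownian loop. Section~\ref{sec:prelim} collects the facts about the soup that we need. The proof then has four parts.

In Section~\ref{sec:tight} we introduce a worst-case cost of connecting points in a ball. It is subadditive over smaller balls, and this lets us bound all its moments by one of its quantiles, $Q(\eps)$. No arm exponent is used.

In Section~\ref{sec:pos} we show that no macroscopic path is much cheaper than $Q(\eps)$. If cheap crossings exist, we take the lowest one, allowing it to ignore both the cost and the very small loops at places of large harmonic measure. By Makarov's theorem these places carry most of the harmonic measure, yet form a set of dimension close to $1$, so the allowance costs little. It follows that cheap paths exist above the crossing. Conformal invariance then produces them everywhere, contradicting the choice of $Q$.

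In Section~\ref{sec:unique} we show that any two subsequential limits are proportional. Where the soup has no loops in a long range of scales, both metrics are close to multiples of the Euclidean metric. We prove that geodesics spend a positive fraction of their length in such places, which forces the optimal bi-Lipschitz constants to agree.

In Section~\ref{sec:final} we identify the normalization as an exact power. Conformal covariance follows, and the boundary is handled by inversion.

\subsection{Relationship with other work}
The proofs do not rely on the theorems of \cite{M,MT}. For $\kappa<4$ our metric is a constant multiple of theirs, and $\theta$ is the distance exponent of \cite{MT}. From \cite{M} we take the plan of normalizing by a worst-case cost and proving positive definiteness afterwards. Improving an optimal bi-Lipschitz constant by local modifications along a geodesic is the strategy of Gwynne and Miller \cite{GM}, which \cite{MT} also follows. Lemma~\ref{lem:rough}(i) is a simple case of the straight-run argument of Aizenman and Burchard \cite{AB}. The chemical distance for $\kappa\in(4,8)$ is constructed in \cite{MY}. The conformally invariant $\CLE_4$ metric of \cite{KKMT} is a different object: it is a metric on the set of loops.

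\subsection{Notation}
Constants $c,C\in(0,\infty)$ may change from line to line. We call $\FN_\eps(P)$ the \emph{cost} of $P$ at \emph{mesh} $\eps$. The cost is monotone, subadditive, and continuous for the Hausdorff distance. For $\eps\le\eps'$, a covering argument gives
\begin{equation}\label{eq:cover}
\FN_{\eps'}(A)\le C(\eps'/\eps)^2\,\FN_\eps(A),\qquad \FN_{\eps'}(P)\le C(\eps'/\eps)\,\FN_\eps(P)\quad\text{if }\operatorname{diam}P\ge\eps',
\end{equation}
for any set $A$ and any path $P$. In particular, a conformal map changes costs by a bounded factor on each compact set. We put $Z_s(P)=\{z\in s\Z^2:\dist(z,P)<s\}$, so that $\#Z_s(P)\asymp s^{-2}\FN_s(P)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Loop soups and carpets}
Fix $\kappa\in(8/3,4]$. Let $\Lambda$ be a Brownian loop soup \cite{LW} in $\C$ of intensity $(3\kappa-8)(6-\kappa)/(4\kappa)\in(0,1/2]$. We write $\Lambda_D$ for its loops contained in $D$, and $\Lambda^\delta$ for its loops of diameter at most $\delta$. The law of $\Lambda_D$ is conformally invariant, and $\Lambda_D\setminus\Lambda^\delta$ is finite if $D$ is bounded. An annulus contains a loop surrounding its hole with a positive probability depending only on its modulus. Hence a fixed point is a.s.\ surrounded by arbitrarily small loops.

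A \emph{filled cluster} is the closure of an outermost cluster of loops, together with the regions it encloses. The carpet is the complement of the interiors of the filled clusters. A point or path is \emph{free} if it meets no loop of the soup under consideration. A path in the carpet is \emph{buried} if, apart from its endpoints, it avoids the filled clusters and the domain boundary. The following hold a.s.\ for $\Lambda_D$ when $D$ is a Jordan domain.

\begin{enumerate}[(F1)]
\item The filled clusters are disjoint closed Jordan disks in $D$, only finitely many exceed any given diameter, and their boundaries form a $\CLE_\kappa$ \cite{SW}. They are dense, so the carpet is homeomorphic to the standard Sierpi\'nski carpet \cite{Wh2}. Thus for each $\eta>0$ there is $\eta'>0$ such that any two points of the carpet at distance less than $\eta'$ are joined by a buried path of diameter less than $\eta$.
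\item Each compact subset of the interior of a filled cluster is separated from $\infty$ by finitely many loops of that cluster \cite[Theorem~4.1]{BCL}. Thus a free path which meets the carpet lies in it.
\item Let $U\Subset D$ be a fixed Jordan domain, and let $K_U$ be the closure of the union of $\partial U$ and the clusters meeting $\partial U$. Given the clusters not contained in $U$, the other loops form independent soups in the components of $U\setminus K_U$ \cite{SW,QW1}. We call these components the \emph{fresh domains} of $U$.
\end{enumerate}

By (F1), a path in the carpet is a uniform limit of buried paths with the same endpoints, so infima of costs may be taken over buried paths. We use this without comment, as well as the following consequence. A path with endpoints in the carpet can be replaced by a buried path in any neighborhood of the union of the path and the filled clusters it meets.

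On a bounded set, $\Lambda^\delta$ has the law of the soup in a large disk conditioned on an event of positive probability. So local statements which hold a.s., or with probability tending to $1$, carry over to $\Lambda^\delta$. We denote its carpet by $X^\delta$.

\begin{lemma}\label{lem:small}
The largest diameter of a cluster of $\Lambda^\delta$ meeting a given bounded set tends a.s.\ to $0$ as $\delta\to0$. The largest diameter of a filled cluster of $\Lambda^1$ meeting $\D$ has an exponential tail.
\end{lemma}
\begin{proof}
By (F1) there is $\eta>0$ such that, with positive probability, no cluster of $\Lambda_\D$ crosses the annulus $\{1/2\le|z|\le1-\eta\}$. The event that it is crossed by a cluster of $\Lambda^\delta$ for every $\delta$ is a tail event, and so has probability $0$. Scaling and translation give the first claim. The second follows by a Peierls argument, since $\Lambda^1$ has finite range of dependence.
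\end{proof}

\begin{lemma}\label{lem:fresh}
The following hold a.s.
\begin{enumerate}[(i)]
\item The fresh domains of $U$ are simply connected with locally connected boundaries, and only finitely many exceed any given diameter.
\item Every nonconstant free path is a uniform limit of free paths with the same endpoints which, apart from those endpoints, avoid $K_U\cap U$ for every $U$.
\item If $W\subset D$ is open and $K\subset W$ is compact, then for each $\eta>0$ only finitely many path components of the set of free points of $W$ meet $K$ and have diameter at least $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\delta$ so that the clusters of $\Lambda_D\cap\Lambda^\delta$ have diameter less than a given $\eta$. The union of $\partial U$ and the loops in $K_U$ of diameter more than $\delta$ is a finite union of curves of diameter less than $\eta$. The other loops in $K_U$ lie in clusters of diameter less than $\eta$ attached to these curves. So $K_U$ is a finite union of continua of diameter at most $3\eta$. As $\eta$ is arbitrary, $K_U$ is a locally connected continuum, and (i) follows from \cite[Chapter~VI]{Wh1}.

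For (ii), take $\eta$ less than the diameter of the path. By (F2) the path lies in the carpet of $\Lambda_D\cap\Lambda^\delta$, and it has positive distance from the finitely many larger loops. Approximate it by paths buried in that carpet.

For (iii), take finitely many disks $U\Subset W$ of diameter less than $\eta$ whose concentric halves cover $K$. Each component in question contains a path from one of the halves to $\partial U$. By (ii) and (F2), it meets the carpet of a fresh domain of $U$ whose diameter is bounded below. The free points of that carpet are connected by (F1), so (iii) follows from (i).
\end{proof}

Together with the continuity of the cost, (F1) and Lemma~\ref{lem:fresh} allow the infima and suprema of costs below to be computed over countable families. We do not discuss measurability further.

\begin{lemma}\label{lem:rough}
\begin{enumerate}[(i)]
\item Almost surely, for every $\delta>0$, every nonconstant rectifiable path has a point which is surrounded by a loop of $\Lambda^\delta$.
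\item Let $V$ be a bounded simply connected domain and $t\in\partial V$. The probability that a cluster of $\Lambda_V$ of diameter at least $Rh$ meets $B(t,h)$ tends to $0$ as $R\to\infty$, uniformly in $V,t,h$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The path has a point $w$ where it has a nonzero derivative. Fix a small $\eta$ and put $\rho_k=\eta^k$. Call $z\in(\eta\rho_k/10)\Z^2$ \emph{open} at level $k$ if the following holds for some $e$ in a fixed $\eta/10$-net of $\partial\D$: none of the disks $B(z+4j\eta\rho_ke,\eta\rho_k)$, $1\le j\le1/(4\eta)$, is surrounded by a loop in the concentric disk of twice the radius. This has probability $O(\eta^{-1}e^{-c/\eta})$, and the levels are independent. If the conclusion fails, then the grid point nearest to $w$ is open at every large level. A sequence of nearest grid points has $O(\eta^{-2})$ continuations at each level, so for small $\eta$ a first moment bound excludes this.

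(ii) Scale so that $Rh=1$; we may assume $\operatorname{diam}V\ge1$. Take a continuum in $\C\setminus V$ which contains $t$ and has diameter between $1/20$ and $1/10$. Map its exterior to $\D$, sending $\infty$ to $0$. By the Beurling estimate, the cluster in question is mapped into a cluster of $\Lambda_\D$ joining $B(0,1-c)$ to $\{|z|\ge1-CR^{-1/2}\}$. Now apply (F1).
\end{proof}

\subsection{Local events}
Let $D$ be bounded, with $\ol{B(z,30r)}\subset D$. Finitely many loops of $\Lambda_D$ meet both $\partial B(z,25r)$ and $\partial B(z,30r)$. Call their passages from the inner circle to the outer circle the \emph{excursions}. Let $\CG_{z,r}$ be generated by the remaining parts of these loops, the way in which those parts are paired, and all other loops not contained in $B(z,30r)$.

Given $\CG_{z,r}$, the loops in $B(z,30r)$ form a soup. The excursions are independent of that soup and of each other, and are Brownian motions conditioned on their exit points. This is the usual Markov decomposition of the loop measure; see \cite{LW,QW2}.

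A random variable is \emph{$(z,r)$-local} if it is a function of $\Lambda_{B(z,30r)}$ and the trace of the excursions in $B(z,20r)$. It is then $\CG_{z',r}$-measurable whenever $|z-z'|\ge60r$. We write $\p_*$ for the law of $\Lambda_{B(0,40)}$.

\begin{lemma}\label{lem:mix}
For each $\eta>0$ there is $\eta'>0$ with the following property. Let $E$ be a $(0,1)$-local event on which $B(0,20)$ contains a free path of diameter at least $1/10$. If $\p_*[E]\le\eta'$, then $\p[E\mid\CG_{0,1}]\le\eta$ a.s., for every $D$.
\end{lemma}
\begin{proof}
By Harnack's inequality, changing the endpoints of an excursion changes the law of its trace in $B(0,20)$ by a density between $1/C$ and $C$. Each number $n$ of excursions has positive $\p_*$-probability. So $\p[E\mid\CG_{0,1}]\le C_n\p_*[E]$ when there are $n$ excursions. On the other hand, with probability at least some $p>0$, an excursion meets every path of diameter at least $1/10$ in $B(0,20)$. Hence also $\p[E\mid\CG_{0,1}]\le(1-p)^n$.
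\end{proof}

\begin{lemma}\label{lem:animal}
Let $U\Subset D$ and $\eta>0$, and let $G$ be nonincreasing with $I=\int_0^\infty G(u)^{1/2}du\in(0,\infty)$. Suppose that $\xi_z\ge0$ is $(z,s)$-local and $\p[\xi_z>u\mid\CG_{z,s}]\le G(u)$, for each $z\in s\Z^2$ near $U$. With probability tending to $1$ as $s\to0$, at a rate independent of the $\xi_z$,
\[
\sum_{z\in Z_s(P)}\xi_z\le CI\,\#Z_s(P)\qquad\text{for every path $P\subset U$ with }\operatorname{diam}P\ge\eta.
\]
Here $C$ is an absolute constant.
\end{lemma}
\begin{proof}
On each coset of $60s\Z^2$, the $\xi_z$ are dominated by i.i.d.\ variables with tail $G$. For such variables, Martin \cite{Mar} proved that the greatest weight of a lattice animal of size $n$ containing the origin, divided by $n$, converges a.s.\ to a limit at most $CI$. The part of $Z_s(P)$ in a coset lies in an animal of that coset of size at most $C\#Z_s(P)$, which contains one of boundedly many base points.
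\end{proof}

The two lemmas together have a consequence that we use repeatedly. If a local event has $\p_*$-probability close enough to $1$, then along every macroscopic free path $P$ its translated and rescaled copies hold at all but a prescribed small fraction of $Z_s(P)$.

\section{Tightness}\label{sec:tight}

In this section we define the local cost that controls all distances, and we bound its moments.

A \emph{$(z,r)$-crossing} is a free path in $\ol{B(z,10r)}$ from a point of $B(z,r)$ to a point outside $B(z,2r)$. Let $P_1,\dots,P_n$ be a sequence of such crossings. A \emph{shortcut} for it consists of indices $0=j_0<\dots<j_m=n$ and free paths $P'_1,\dots,P'_m$ in $B(z,11r)$, where $P'_k$ runs from the start of $P_{j_{k-1}+1}$ to the end of $P_{j_k}$. Define the $(z,r)$-local variable
\[
Y_\eps(z,r)=\sup_{P_1,\dots,P_n}\ \inf_{\text{shortcuts}}\ \FN_\eps(P'_1\cup\dots\cup P'_m),
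\]
with value $0$ if there is no crossing.

\begin{proposition}\label{prop:mom}
There are $\delta_0>0$ and a nondecreasing function $Q\colon(0,1]\to(0,\infty)$ such that the following hold for $\eps\le r\le1$, with $q(\eps,r)=r^2Q(\eps/r)$.
\begin{enumerate}[(i)]
\item $\E[Y_\eps(z,r)^p\mid\CG_{z,r}]^{1/p}\le C_p\,q(\eps,r)$ for every $p$ and every $D$.
\item $\p_*[Y_\eps(0,1)\ge cQ(\eps)]\ge c$.
\item $q(\eps,r)\le Cr^{1+\delta_0}Q(\eps)$.
\end{enumerate}
\end{proposition}

We first show that $Y$ is subadditive, and then that refining the mesh increases lengths by a large factor.

\begin{lemma}\label{lem:replace}
Let $P$ be a free path of diameter at least $20r$, and let $A$ be the union of finitely many disjoint subpaths. The endpoints of $P$ are joined by a free path in $(P\setminus A)\cup A'$, where $A'$ lies within distance $12r$ of $A$ and
\[
\FN_\eps(A')\le2\sum_{z\in Z_r(A)}Y_\eps(z,r).
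\]
Moreover, $Y_\eps(0,1)\le2\sum_{z\in r\Z^2\cap B(0,11)}Y_\eps(z,r)$ for $r\le1/40$.
\end{lemma}
\begin{proof}
Write $z(u)$ for a point of $r\Z^2$ nearest to $u$. Consider a subpath ending at $y$. From its current point $u$, follow it until it reaches $\partial B(z(u),2r)$; this is a crossing. Repeat until the remainder stays in $B(z(u),2r)$. Then go to $y$, continue along $P$ in either direction to a first point $w$ at distance $7r$ from $z(y)$, and return to $y$. The passage from $u$ to $w$ is a $(z(u),r)$-crossing, and the return is a reversed $(z(y),r)$-crossing.

We have thus written the path as a concatenation of crossings, reversed crossings, and pieces of $P\setminus A$. Take each $z$ and each of the two orientations in turn. Choose a shortcut for the pieces of that type which are still present, and let each $P'_k$ replace everything between its two endpoints. The result is again a concatenation. This proves the first claim.

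For the second, apply the same procedure to a sequence of $(0,1)$-crossings, treating the jump from the end of each to the start of the next as a piece. The runs between the surviving jumps form a shortcut.
\end{proof}

In particular, two points joined by a subpath of diameter at most $r$ of a long free path are joined at cost at most $C\max_zY_\eps(z,r)$. Once Proposition~\ref{prop:mom} is proved, the maximum over $z\in r\Z^2$ in a compact subset of $D$ satisfies
\begin{equation}\label{eq:max}
\big\|\max_zY_\eps(z,r)\big\|_p\le C_p\,r^{-2/p}q(\eps,r)\le C_p\,r^{1+\delta_0-2/p}Q(\eps).
\end{equation}

\begin{lemma}\label{lem:gain}
For each $M$ there is $L\ge40$ such that the following holds with probability at least $1-Ce^{-c/\eps}$. Every union $A$ of paths in $B(0,11)$ which have diameter at least $1$ and avoid $\Lambda_{B(0,30)}$ satisfies $\FN_{L\eps}(A)\le(L/M)\FN_\eps(A)$.
\end{lemma}
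\begin{proof}
Fix $M'$. We claim that, with probability tending to $1$ as $L\to\infty$, each path in $B(0,3)$ of diameter at least $1$ avoiding $\Lambda_{B(0,4)}$ has $\FN_{1/L}\ge M'/L$. Otherwise, by \eqref{eq:cover}, a sequence of such paths converges to a continuum of finite length. That continuum contains a rectifiable arc, and none of its points is surrounded by a small loop. This contradicts Lemma~\ref{lem:rough}(i).

Place copies of this event, scaled by $L\eps$, at the points of $L\eps\Z^2$. They have finite range of dependence. By a Peierls argument, with the stated probability they hold at no less than half of the $N$ points of $Z_{L\eps}(A)$, for every $A$. Then $\FN_\eps(A)\ge cNM'L\eps^2$, while $\FN_{L\eps}(A)\le CN(L\eps)^2$. Take $M'=CM$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mom}]
For $p\ge2$, let $Q_p(\eps)$ be the supremum over $D$ of the essential supremum of $\E[Y_\eps(0,1)^p\mid\CG_{0,1}]^{1/p}$. Clearly $c\eps\le Q_p(\eps)\le C$. Let $M\ge4$ be a large absolute constant, take $L$ from Lemma~\ref{lem:gain}, and put $r=1/L$. Every path in a shortcut for $(0,1)$ has diameter at least $1$. So for small $\eps$,
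\begin{equation}\label{eq:gain}
Q_p(L\eps)\le(2L/M)\,Q_p(\eps).
\end{equation}

Write $Y_z=Y_\eps(z,r)$ for the $n\le CL^2$ points in Lemma~\ref{lem:replace}. Suppose that $\p[Y_z>a\mid\CG_{z,r}]\le\eta$ for all $z$. Let $H_z$ be the number of $z'$ with $|z'-z|\ge60r$ and $Y_{z'}>a$. This variable is $\CG_{z,r}$-measurable. For an absolute constant $C_0$,
\[
\Big(\sum_zY_z\mathbf 1_{Y_z>a}\Big)^p\le\sum_z(C_0+H_z)^{p-1}Y_z^p.
\]
If $\eta$ is small in terms of $p$ and $L$, then $\E[(C_0+H_z)^{p-1}\mid\CG_{0,1}]\le2C_0^{p-1}$. Since $\CG_{0,1}\subset\CG_{z,r}$, conditioning on $\CG_{z,r}$ and scaling give
\[
Q_p(\eps)\le2na+4C_0n^{1/p}L^{-2}Q_p(L\eps)\le2na+(C/M)Q_p(\eps),
\]
with $C$ absolute. We choose $M\ge2C$ and obtain $Q_p(\eps)\le4na$.

By Lemma~\ref{lem:mix} and scaling, the assumption on $a$ holds whenever $\p_*[Y_{L\eps}(0,1)>L^2a]\le\eta'$. As $Y_{L\eps}\le CL^2Y_\eps$, we conclude that $\p_*[Y_\eps(0,1)\ge c_pQ_p(\eps)]\ge c_p$. This implies $Q_p\le C_pQ_2$, so (i) and (ii) hold with $Q=Q_2$. Iterating \eqref{eq:gain} gives (iii) with $L^{\delta_0}=2$. For $\eps$ bounded away from $0$ all the claims are trivial.
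\end{proof}

\section{Positive definiteness}\label{sec:pos}

We now prove that $Q(\eps)$ is also a lower bound for the cost of macroscopic paths.

\begin{proposition}\label{prop:pos}
For each $\eta>0$ there is $a>0$ such that, for all $\eps\le1$, with $\p_*$-probability at least $1-\eta$ every free path in $B(0,20)$ of diameter at least $\eta$ has cost at least $aQ(\eps)$.
\end{proposition}

Section~\ref{sec:circ} shows that if this fails, then cheap circuits exist everywhere. Section~\ref{sec:posproof} derives a contradiction, and Section~\ref{sec:conseq} gives the consequences.

\subsection{Cheap crossings produce cheap circuits}\label{sec:circ}
We need the following uniform form of one half of Makarov's theorem \cite{Mak}.

\begin{lemma}\label{lem:mak}
Fix $\delta>0$. Let $V$ be a bounded simply connected domain, let $o\in V$ satisfy $\dist(o,\partial V)=1/2$, and let $\omega$ be harmonic measure from $o$. Then $\omega\{u:\omega(B(u,s/4))<s^{1+\delta}\}\to0$ as $s\to0$, uniformly in $V$.
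\end{lemma}
\begin{proof}
Let $\varphi\colon\D\to V$ be conformal with $\varphi(0)=o$. The Bloch function $g=\log(\varphi'/\varphi'(0))$ satisfies $\int|g(re^{it})|^4dt\le C\log^2(2/(1-r))$ \cite[Theorem~8.9]{P}. Apply Chebyshev's inequality at the radii $1-2^{-j}$. For any $\gamma>0$, outside a set of angles of measure $O(1/\log(1/y))$ we get $|\varphi'(re^{it})|\le C(1-r)^{-\gamma}$ for all $r\ge1-y$.

Divide $\partial\D$ into arcs of length $y\approx20s^{1+\delta}$. The images of the remaining angles in one arc form a set of diameter $O(y^{1-\gamma})$, which is less than $s/4$ if $\gamma$ and $s$ are small. Discard the arcs in which these angles have density less than $1/2$.
\end{proof}

\begin{lemma}\label{lem:circ}
Suppose that Proposition~\ref{prop:pos} fails. Then there is a sequence $\eps_n\to0$ with the following property. For each bounded simply connected $V$, each compact $K\subset V$ and each $b>0$, with probability tending to $1$ there is a $\Lambda_V$-free circuit in $V$ around $K$ of cost at most $bQ(\eps_n)$.
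\end{lemma}
\begin{proof}
\step{1}{Choice of thresholds}
Let $R=(0,1)\times(-10,10)$, and work with $\Lambda_R$. A \emph{traverse} of width $w$ is a path in $[0,1]\times(-w,w)$ from the left side to the right side. Let $Q(\eps_n)T_n(w)$ be the least cost of a free traverse of width $w$.

Every path of diameter at least $\eta$ in $B(0,20)$ contains a traverse of width $2$ of one of finitely many similar copies of $R$. Removing loops preserves freeness. So if the proposition fails, we can choose $\eps_n\to0$ such that $T_n(w)$ converges in law in $[0,\infty]$ for every rational $w\in[2,3]$, and the mass $F(w)$ of the limit at $0$ satisfies $F(2)>0$.

Fix $\eta>0$. Since $F$ is monotone, there are rational $w<w'$ with $F(w')\le F(w)+\eta$. Choose $a>0$ with $\limsup_n\p[T_n(w')\le2a]\le F(w')+\eta$. Choose $\lambda_n=o(Q(\eps_n))$ so that the probability of a free traverse of width $w$ and cost at most $\lambda_n$ tends to $F(w)$. Call such a traverse \emph{cheap}. We next choose small numbers $s\gg r\gg\rho$, in this order, and then let $n\to\infty$. Put $\delta=\delta_0/3$ and $o=(1/2,8)$.

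\step{2}{The lowest traverse with defects}
Tile $R$ by closed squares of side $\rho$. A set is \emph{above} a traverse $P$ if it lies in the component of $\ol R\setminus P$ containing the top side. For a set $\CV$ of squares, let $V$ be the interior of their union. Call $z\in s\Z^2$ \emph{exposed} if $\dist(z,\partial R)\ge40s$ and Brownian motion from $o$ hits $B(z,s)$ before leaving $V$ with probability at least $s^{1+\delta}$. Let $S(\CV)$ be the union of the disks $B(z,s)$ over exposed $z$. This set increases with $\CV$.

For an integer $k\ge1$, say that $(\CV,k)$ is \emph{realized} if there is a traverse $P$ of width $w$ such that:
\begin{itemize}
\item all squares of $\CV$ are above $P$;
\item $P$ meets no loop, except possibly loops of diameter at most $r$ contained in $S(\CV)$;
\item $\FN_{\eps_n}(P\setminus S(\CV))\le k\lambda_n$.
\end{itemize}
Let $E$ be the event that some pair with $\#\CV-k/2\ge-1/2$ is realized. It occurs if there is a cheap traverse, and such a pair has $k\le C\rho^{-2}$. On $E$, \emph{select} the realized pair maximizing $\#\CV-k/2$, breaking ties in a fixed order, and let $P$ realize it.

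By the monotonicity of $S$, the selected $\CV$ consists of all the squares above $P$. Furthermore,
\begin{equation}\label{eq:lowest}
\text{every square above a cheap traverse $P_0$ belongs to $\CV$.}
\end{equation}
Indeed, the lower envelope of $P$ and $P_0$ is a traverse in $P\cup P_0$, and every square above either of them is above it. If \eqref{eq:lowest} failed, it would realize a pair $(\CV',k+1)$ with $\CV'\supsetneq\CV$.

Call a loop \emph{unseen} if it lies in $V$, or if it has diameter at most $r$ and lies in $S(\CV)$. Whether $(\CV,k)$ is realized does not depend on the unseen loops. The event that no better pair is realized is increasing. By the Harris inequality \cite[Theorem~20.4]{LP}, every decreasing event $G$ of the unseen loops therefore satisfies
\begin{equation}\label{eq:fkg}
\p[G\cap\{(\CV,k)\text{ is selected}\}]\le\p[G]\,\p[(\CV,k)\text{ is selected}].
\end{equation}

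\step{3}{The defects cost little}
We show that $\p[E]\le F(w)+5\eta$ for large $n$. Let $Z$ be the set of exposed $z$ for which $B(z,s)$ meets $P$. A Brownian motion which hits such a disk has probability at least $c$ of hitting $P$ before leaving $B(z,3s)$. As $P\cap V=\emptyset$, it follows that $\#Z\le Cs^{-1-\delta}$.

The path $P$ starts on $\partial R$ and avoids all loops of diameter more than $r$. By (F2) and Lemma~\ref{lem:fresh}(iii), for small $r$ the following hold for all such paths with probability at least $1-\eta$. First, $P$ stays as close to the carpet as we wish. Second, each free subpath of diameter at least $s$ which meets $\{\dist(\cdot,\partial R)\ge30s\}$ lies in the carpet. For the second point, note that only finitely many free components are relevant, and that each one outside the carpet is enclosed by finitely many loops.

Keep the initial and final subpaths of $P$ outside $\bigcup_{z\in Z}B(z,s)$, and the other maximal subpaths outside this set which leave $\bigcup_{z\in Z}B(z,2s)$. By (F1), each portion between two kept subpaths can be replaced by a free path within distance $s$ of it. Apply Lemma~\ref{lem:replace} at scale $s$ to these replacements. For small $s$ we obtain a free traverse of width $w'$ and cost at most
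\[
k\lambda_n+Cs^{-1-\delta}\max_zY_{\eps_n}(z,s).
\]
By \eqref{eq:max} with $2/p\le\delta$, for small $s$ and large $n$ this is at most $2aQ(\eps_n)$ with probability at least $1-\eta$. The bound on $\p[E]$ follows from Step~1.

\step{4}{Covering a set of positive harmonic measure}
For each of the finitely many $\CV$ which can be selected, let $V_0$ be the component of $V$ containing $o$. It is simply connected. Let $\varphi\colon\D\to V_0$ be conformal with $\varphi(0)=o$. There is an absolute $r_1>0$ with $\varphi(B(0,r_1))\subset B(o,1/2)$.

Call a square not in $\CV$ \emph{plugged} if a loop of diameter at most $r$ contained in $S(\CV)$ surrounds its $2\rho$-neighborhood. Such a loop is unseen and does not lie in $V_0$. Let $I\subset\partial\D$ be the set of points mapped into plugged squares, and let $|I|$ be its normalized length. Thus $I$ is independent of $\Lambda_{V_0}$.

The part of $\partial V_0$ at distance at least $1/4$ from $\partial R$ has harmonic measure bounded below by an absolute constant. By Lemma~\ref{lem:mak}, for small $s$ at least half of that measure is carried by points within $3s/4$ of an exposed $z$. A square not in $\CV$ containing such a point is plugged with probability tending to $1$ as $\rho/r\to0$. Hence $\p[|I|\ge c_0]\ge c_0$ for an absolute $c_0>0$.

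Choose $y>0$ so that $|\varphi(\zeta)-\varphi(\zeta')|<\rho$ whenever $|\zeta-\zeta'|\le y$, for every $\CV$. Call $\zeta\in\partial\D$ \emph{covered} if there is a crosscut of $\D$ which
\begin{itemize}
\item avoids the soup $\varphi^{-1}(\Lambda_{V_0})$,
\item separates $B(\zeta,y)\cap\D$ from $B(0,r_1)$, and
\item has cost at most $A\lambda_n$ inside $\ol{B(0,1-y/2)}$.
\end{itemize}
Here $A$ is a large constant, independent of $n$, which accounts for the distortion of $\varphi^{-1}$.

Suppose that $\CV$ is selected and $P_0$ is a cheap traverse, which we may take to be simple. Then $P_0$ avoids the $2\rho$-neighborhood of each plugged square. By \eqref{eq:lowest} that neighborhood is not above $P_0$, so $P_0$ separates it from $B(o,1/2)$. Therefore every point of $I$ is covered, by the preimage of a subarc of $P_0$.

The event $G$ that every point of $I$ is covered is a decreasing event of the unseen loops. Summing \eqref{eq:fkg} over all pairs and using Step~3, we find for each large $n$ some $\CV$ with $\p[G]\ge1-6\eta/F(2)$. Conditioning on $I$, we obtain a deterministic set $I$ with $|I|\ge c_0$ which is entirely covered with probability at least $1-C\eta$. The constant $C$ does not depend on $\eta$.

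\step{5}{Averaging over rotations}
The soup $\varphi^{-1}(\Lambda_{V_0})$ has the rotation invariant law of $\Lambda_\D$. By Fubini's theorem and Markov's inequality, with probability at least $1-C\eta/c_0$ the set of rotations of $I$ which are not entirely covered has normalized measure less than $c_0$. Each $\zeta\in\partial\D$ lies in a set of rotations of $I$ of measure at least $c_0$. So on this event every $\zeta$ is covered.

Take the crosscuts for a $y/2$-net of $\partial\D$. Their union contains a free circuit in $\ol{B(0,1-y/2)}$ around $B(0,r_1)$, of cost at most $CAy^{-1}\lambda_n=o(Q(\eps_n))$.

Since $\eta$ was arbitrary, conformal invariance gives the lemma whenever $K$ is a hyperbolic ball of the radius corresponding to $r_1$. For general $K$, cover a connected compact set containing $K$ by finitely many such balls, and take the outer boundary of the union of their circuits.
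\end{proof}

\subsection{Proof of Proposition~\ref{prop:pos}}\label{sec:posproof}
Suppose that the proposition fails, and let $\eps_n$ be as in Lemma~\ref{lem:circ}. We show that $Y_{\eps_n}(0,1)/Q(\eps_n)\to0$ in $\p_*$-probability, which contradicts Proposition~\ref{prop:mom}(ii).

By Lemma~\ref{lem:fresh}(iii), only finitely many free components of $W=B(0,21/2)$ contain a crossing. Any sequence of crossings has a shortcut which uses each of these components at most once. It therefore suffices to show that the largest cost of joining two endpoints of crossings in the same component, by a free path in $B(0,11)$, is $o(Q(\eps_n))$ in probability.

Fix a small $r$. By Lemma~\ref{lem:fresh}(iii), applied in disks of radius comparable to $r$, there is a finite set of points such that each endpoint of a crossing is joined to one of them by a free path of diameter at most $r$. By \eqref{eq:max}, these connections cost at most $r^{1/2}Q(\eps_n)$ with probability close to $1$. So we need only treat the two endpoints of a single free path $P\subset W$, chosen independently of $n$.

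We may take $P$ to be simple and as in Lemma~\ref{lem:fresh}(ii). Remove from it two end pieces of diameter less than $r$. Choose a polygonal Jordan domain $U\subset W$ with rational vertices which contains the remaining arc but neither endpoint. This arc extends along $P$ to a crosscut of a fresh domain $V$ of $U$.

There are countably many choices of $U$ and $V$. So by (F3) and Lemma~\ref{lem:circ}, with probability tending to $1$ the arc is surrounded in $V$ by a free circuit of cost $o(Q(\eps_n))$. The circuit must meet both end pieces. One more use of \eqref{eq:max}, followed by $r\to0$, completes the proof. \qed

\subsection{Consequences}\label{sec:conseq}
Let $U\Subset D$ and $\eta>0$. Apply Lemmas~\ref{lem:mix} and~\ref{lem:animal} to Propositions~\ref{prop:mom} and~\ref{prop:pos}. With probability tending to $1$ as $s\to0$, uniformly in $\eps\le s$, every free path $P\subset U$ of diameter at least $\eta$ satisfies
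\begin{equation}\label{eq:compare}
\FN_\eps(P)\ge c\,\#Z_s(P)\,q(\eps,s),\qquad\sum_{z\in Z_s(P)}Y_\eps(z,s)^j\le C\,\#Z_s(P)\,q(\eps,s)^j\quad(j=1,2).
\end{equation}
The constants do not depend on $U$ or $\eta$. By Lemma~\ref{lem:replace}, the endpoints of $P$ can then be joined at cost at most $C\#Z_s(P)q(\eps,s)$.

\begin{proposition}\label{prop:power}
There is $\theta\in(1,2)$ with $Q(\eps)\asymp\eps^{2-\theta}$.
\end{proposition}
\begin{proof}
With $\p_*$-probability bounded below, the following hold for both of the meshes $\eps'=s$ and $\eps'=\eps s$: some free path in $B(0,11)$ with endpoints at distance at least $1$ has cost at most $CQ(\eps')$, and every such path in $B(0,20)$ has cost at least $cQ(\eps')$. Let $s$ be small, so that \eqref{eq:compare} also holds at mesh $\eps s$.

The path for mesh $s$ has $\#Z_s\le Cs^{-2}Q(s)$. Replacing it at mesh $\eps s$ gives $Q(\eps s)\le CQ(s)Q(\eps)$. The path $P$ for mesh $\eps s$ gives
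\[
CQ(\eps s)\ge c\,\#Z_s(P)s^2Q(\eps)\ge c\,\FN_s(P)Q(\eps)\ge cQ(s)Q(\eps).
\]
Thus $Q(\eps s)\asymp Q(\eps)Q(s)$, and Fekete's lemma gives the power law. Proposition~\ref{prop:mom}(iii) gives $\theta>1$.

Finally, $B(z,\eps)$ is surrounded by a loop of diameter less than $1$ with probability $1-O(\eps^c)$. Hence $\E_*Y_\eps(0,1)\le C\eps^c$, and $\theta<2$ by Proposition~\ref{prop:mom}(ii).
\end{proof}

From now on we use the normalized cost $\ell_\eps=\eps^{\theta-2}\FN_\eps$, and we normalize $Y$ in the same way. The function $q(\eps,s)$ then becomes comparable to $s^\theta$, and $\ell_{r\eps}(rP)=r^\theta\ell_\eps(P)$. On a carpet we write $d_\eps=\eps^{\theta-2}\Fd_\eps$. Away from the domain boundary, (F1) and \eqref{eq:max} show that the $d_\eps$ are tight for locally uniform convergence. By Proposition~\ref{prop:pos}, their subsequential limits vanish only on the diagonal.

The cost is not additive along a path. To deal with this, call $P\colon[0,T]\to\C$ a \emph{$\beta$-unit path} if
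\[
\ell_\eps(P[t,t'])\le t'-t+\beta\qquad\text{for all }t<t'.
\]

\begin{lemma}\label{lem:unit}
For each $A,\beta>0$ there is $\omega>0$ such that the following holds for small $\eps$. Let $P$ be a path in a set $X$ with $\ell_\eps(P)\le A$. Suppose that any two points of $P$ at distance at most $2\eps$ are joined in $X$ by a path of cost at most $\omega$. Then the endpoints of $P$ are joined by a $\beta$-unit path of duration at most $\ell_\eps(P)+\beta$, made of pieces of $P$ and such connections.
\end{lemma}
\begin{proof}
Let $P_1$ be an initial piece of $P$ of cost $\beta/4$, or all of $P$ if its cost is smaller. Find the last point of $P$ within $2\eps$ of $P_1$. Follow $P_1$ to a point within $2\eps$ of this last point, connect to it, and repeat from there. The pieces $P_i$ have disjoint $\eps$-neighborhoods, so their costs sum to at most $\ell_\eps(P)$, and there are at most $4A/\beta+1$ of them. Give the $i$th stage the duration $\ell_\eps(P_i)+\omega\le\beta/3$.
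\end{proof}

A \emph{$\beta$-geodesic} from $x$ to $y$ in a carpet is a buried $\beta$-unit path of duration at most $d_\eps(x,y)+\beta$. By the triangle inequality it satisfies
\begin{equation}\label{eq:geod}
t'-t-3\beta\le d_\eps(P(t),P(t'))\le t'-t+\beta.
\end{equation}
Lemma~\ref{lem:unit} shows that $\beta$-geodesics exist with probability tending to $1$ as $\eps\to0$, provided near-optimal paths stay in a compact subset of the domain. In particular, subsequential limits of $d_\eps$ are locally geodesic.

\section{Uniqueness of the limit up to a constant}\label{sec:unique}

In this section $X=X^1$ is the carpet of the stationary soup $\Lambda^1$. Proposition~\ref{prop:pos} and a Peierls argument give, uniformly in $\eps\le1$,
\begin{equation}\label{eq:linear}
\p[\text{some path in $X$ from $B(0,t)$ has diameter}\ge t\text{ and }\ell_\eps\le ct]\le Ce^{-ct}.
\end{equation}
So near-optimal paths between points of a compact set remain in a tight region.

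\begin{proposition}\label{prop:unique}
Suppose that $\eps_n,\eps_n'\to0$ and that $(X,d_{\eps_n},d_{\eps_n'})$ converges in law to $(X,d,d')$. Then $d'=md$ a.s., for a constant $m\in(0,\infty)$.
\end{proposition}

Section~\ref{sec:hom} shows that the metrics are nearly Euclidean far above the size of the largest loop. Section~\ref{sec:remove} describes the effect of removing loops from a disk. Section~\ref{sec:uproof} combines the two.

\subsection{Large scales}\label{sec:hom}

\begin{lemma}\label{lem:hom}
There are constants $c,C$ such that the following hold for each $\eta>0$.
\begin{enumerate}[(i)]
\item There is $A$ such that, for all $\eps\le1$ and all large $t$, the following has probability at least $1-\eta$. Whenever $h\ge t^{1/3}$ and $x,y\in X\cap B(0,20t)$ satisfy $|x-y|\le h$, they are joined in $X\cap B(x,Ch)$ at cost at most $A(ht)^{1/2}$.
\item For each $t_0$ there is a finite set $\mathcal T\subset[t_0,\infty)$ with the following property. For all $\eps,\eps'\le1$ there are $t\in\mathcal T$ and $\mu,\mu'\in[c,C]$ such that, with probability at least $1-\eta$,
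\[
\big|d_\eps(x,y)-\mu|x-y|\big|+\big|d_{\eps'}(x,y)-\mu'|x-y|\big|\le\eta t\qquad\text{for all }x,y\in X\cap B(0,20t).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $u\in\C$, put $X(u)=X\cap\ol{B(u,1+\dist(u,X))}$. The function $\tau(u,v)=\sup\{d_\eps(x,y):x\in X(u),\,y\in X(v)\}$ is subadditive.

Suppose $|u-v|\le1$. Join $x$ to $y$ along the segments through $u$ and $v$, go around the filled clusters, and apply Lemma~\ref{lem:replace} at scale $1$. By Lemma~\ref{lem:small} and Proposition~\ref{prop:mom}, the resulting paths stay in a disk about $u$ whose radius has an exponential tail, and their cost has all moments bounded uniformly in $\eps$.

Add these costs along a segment of length $h$ between neighbors of $h\Z^2$. The maximum over all such segments in $B(0,100t)$ has $L^8$ norm at most $Ch(t/h)^{1/4}$. Chaining over dyadic $h$ gives (i).

For (ii), put $m(t)=\E\tau(0,t)/t$. It is nonincreasing along powers of $2$, bounded above, and, by \eqref{eq:linear}, bounded below for large $t$. Fix $\gamma>0$. By \eqref{eq:linear} and the moment bounds, there is $A'$ such that for all large $t$ and all $\eps$, $\tau(0,t)$ is within $\gamma t$ in $L^1$ of a function of the loops in $B(0,A't)$.

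Consider a segment $[u,v]$ of length at most $2^{k+J}$, and cut it into pieces of length $2^k$ and a remainder. If $J$ is large in terms of $\gamma$, and $k$ is large, then subadditivity and a variance bound give
\[
\E\big(\tau(u,v)-m(2^k)|u-v|\big)^+\le C\gamma2^{k+J}.
\]
By the pigeonhole principle, there is a large $k$, in a range independent of the meshes, such that $m(2^k)-m(2^{k+J})\le\gamma$ for both meshes. Put $\mu=m(2^k)$. Comparing means gives $\E|\tau(u,v)-\mu|u-v||\le C\gamma2^{k+J}$ for segments of length $2^{k+J}$. The same bound follows for a shorter segment by extending it to full length and using subadditivity. Take $t=2^{k+J}/64$. A finite net and (i) give the uniform statement, if $\gamma$ is small enough.
\end{proof}

\subsection{Removing loops from a disk}\label{sec:remove}
Let $B=B(0,2)$. For $\sigma\in(0,1)$, let $\wh\Lambda$ be obtained from the soup by deleting every loop of diameter more than $\sigma$ in the clusters contained in $B$. In other words, we delete these loops from the fresh domains of $B$. Note that $\wh\Lambda$ retains all loops of diameter at most $\sigma$.

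\begin{lemma}\label{lem:local}
For each $\eta_0,\eta_1\in(0,1/2)$ there are positive constants $a,\eta_2,\eta,M_0,\rho$, with $\eta\le\eta_2$, and a finite set $\Sigma\subset(0,1)$ with the following property. For all small $\eps,\eps'$ there are $\sigma\in\Sigma$ and $\mu,\mu'\in[c,C]$ such that the statements below hold with $\p_*$-probability at least $1-\eta_1$. Here $\ell=\ell_{\sigma\eps}$, $\ell'=\ell_{\sigma\eps'}$ and $\nu=\sigma^{\theta-1}$, and all paths lie in $B(0,3)$.
\begin{enumerate}[(a)]
\item Every free path of diameter at least $1/4$ has $\ell\ge4a$.
\item Any two free points in the carpet of a fresh domain of $B$ of diameter at least $1/4$ are joined by a $\wh\Lambda$-free path with $\ell\le a$.
\item The clusters contained in $B$ which meet $\{|x|\ge2-\eta\}$ have diameter at most $\eta_2$. Also, $2\sum Y_{\sigma\eps}(z,\eta_2)\le a$, the sum being over $z\in\eta_2\Z^2$ within $5\eta_2$ of $\partial B$.
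\item Suppose that a $\wh\Lambda$-free path of diameter at least $\eta/2$ lies in a fresh domain $V$ of $B$ and stays within $10\rho$ of $\partial V$. Then it has a subpath whose endpoints are joined by a $\wh\Lambda$-free path with $\ell\le M_0\nu$, and which makes at least $8M_0/(\mu\rho)$ successive steps of Euclidean length $\rho$.
\item Every $\Lambda^\sigma$-free path from a point $w\in B$, stopped on reaching $\partial B(w,\rho)$, has $\ell\ge(1-\eta_0)\mu\nu\rho$. Its endpoints are joined by a $\Lambda^\sigma$-free path in $B(w,5\rho)$ with $\ell'\le(1+\eta_0)\mu'\nu\rho$.
\end{enumerate}
The same statements hold with $(\eps,\mu)$ and $(\eps',\mu')$ exchanged, and the event that they all hold is $(0,1)$-local.
\end{lemma}
\begin{proof}
We choose the constants in the order listed, each so that its statement fails with probability much less than $\eta_1$. Proposition~\ref{prop:pos} gives (a). The sum in (c) has mean $O(\eta_2^{\theta-1})$, and $\theta>1$. The first part of (c) holds for small $\eta$ by (F1).

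Take $\sigma=1/t$ with $t$ large. By Lemma~\ref{lem:small} we may assume that the filled clusters of $\Lambda^\sigma$ near $B$ are much smaller than $\sigma^{2/3}$. Then every $\Lambda^\sigma$-free path of diameter at least $\sigma^{2/3}$ lies in $X^\sigma$. Rescaling Lemma~\ref{lem:hom}(i), we may also assume that for all $h\ge\sigma^{2/3}$,
\begin{equation}\label{eq:fine}
x,y\in X^\sigma\cap B,\ |x-y|\le h\ \Longrightarrow\ x,y\text{ are joined in $X^\sigma\cap B(x,Ch)$ with }\ell\le A\nu h^{1/2}.
\end{equation}
Inside a fresh domain $V$, a $\Lambda^\sigma$-free path is $\wh\Lambda$-free. So any fixed polygonal path in $V$ can be followed by a $\wh\Lambda$-free path of cost $O(\nu)$. Only finitely many $V$ matter, and each has a Riemann map $\varphi\colon\D\to V$ which is continuous on $\ol\D$.

\step{1}{Proof of (b)}
By (F1), each free point in the carpet of $V$ is joined to a fixed compact subset of $V$ by a free path of small diameter. By \eqref{eq:max} this connection costs at most $a/3$. The two points reached are then joined at cost $O(\nu)$, which tends to $0$ with $\sigma$.

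\step{2}{Cheap spokes}
Let $w\in V$ be chosen as a function of the clusters meeting $\partial B$, and let $u$ be a nearest point of $\partial V$. We construct a \emph{spoke}: a $\wh\Lambda$-free path in $V$ from near $w$ to $\partial V$, of diameter $O(|w-u|)$, any point of which can be joined to its inner end at cost $O(\nu)$.

Since $\theta<2$, we can fix $\gamma$ with $(\theta-1)/\theta<\gamma<1/2$. By (F3) and Lemma~\ref{lem:rough}(ii), with probability tending to $1$ as $\sigma\to0$, the clusters of $\Lambda_V$ meeting $B(u,\sigma^{1/2})$ have diameter at most $\sigma^\gamma$. Going around them gives a path buried in the carpet of $\Lambda_V$, of diameter $O(\sigma^\gamma)$, from $u$ to a point within $\sigma$ of the segment $[u,w]$ and at distance at least $\sigma^{1/2}$ from $u$. By \eqref{eq:max}, any two of its interior points can be joined at cost $\sigma^{\gamma\theta-o(1)}\le\nu$.

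The point of $[u,w]$ at distance $h$ from $u$ is the center of a disk of radius $h$ in $V$. We therefore continue to $w$ using \eqref{eq:fine}, with steps which are a small multiple of the distance from $u$. The costs form a geometric series with sum $O(\nu)$.

\step{3}{Proof of (d)}
A path in $V$ of diameter at least $\eta/2$ has a preimage under $\varphi$ whose diameter is bounded below. If the path is close to $\partial V$, this preimage spans an angle at least some $\alpha>0$.

Take finitely many points $w_j$ whose preimages are closely spaced on a circle near $\partial\D$. By the Beurling estimate, we can arrange that their spokes have preimages of diameter much less than $\alpha$. Join the inner ends of the spokes by following fixed polygonal paths. Any two points on the spokes are then joined at cost at most $M_0\nu$, where $M_0$ depends on neither $\sigma$ nor $\rho$.

If $\rho$ is small, the path in (d) must intersect two spokes whose preimages are at distance at least $\alpha/4$. The subpath between the two intersections has diameter bounded below. It remains to show that $\rho$ times its number of $\rho$-steps tends to infinity as $\rho\to0$, uniformly over all such paths.

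Otherwise the polygons formed by these steps would converge along a subsequence to a nonconstant rectifiable path in $\partial V$. By Lemma~\ref{lem:rough}(i), a loop of diameter less than $\operatorname{diam}(V)/2$ would surround a point of $\partial V$. Such a loop meets $V$, hence lies in $V$ by (F3). This is impossible because $V$ is simply connected.

\step{4}{Proof of (e)}
With $\rho$ fixed, apply Lemma~\ref{lem:hom}(ii) with an accuracy much smaller than $\eta_0\rho$ and $\eta_1$, and with $t_0$ large enough for the preceding steps. Put $\Sigma=\{1/t:t\in\mathcal T\}$. Rescaling gives the two cost bounds. It also shows that leaving $B(w,5\rho)$ costs more than the near-optimal connection, which therefore stays in that disk.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:unique}}\label{sec:uproof}

\step{1}{Optimal constants}
By \eqref{eq:compare}, there are smallest deterministic constants $C_*,C_*'<\infty$ with $d'\le C_*d$ and $d\le C_*'d'$ a.s. Suppose, for a contradiction, that $C_*C_*'>1$.

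Fix $\eta_0$ small in terms of $C_*C_*'$. Fix $\eta_1$ so small that Lemmas~\ref{lem:mix} and~\ref{lem:animal} make the event of Lemma~\ref{lem:local} hold at no less than half of $Z_s(P)$ for all macroscopic free $P$. For a small $f>0$, apply Lemma~\ref{lem:local} to the meshes $\eps_n/f$ and $\eps_n'/f$, and rescale by $s=f/\sigma$.

Either $\mu'/\mu\le(C_*/C_*')^{1/2}$, or the symmetric inequality holds. By symmetry, we may assume the first along a sequence of $f\to0$, and along a subsequence of $n$ for each $f$. We may also take $\sigma$ to be constant on each subsequence. By the choice of $\eta_0$, there is then a fixed $m_+<C_*$ with
\[
\frac{(1+2\eta_0)\mu'}{(1-\eta_0)\mu}\le m_+.
\]
We take limits in the order $n\to\infty$, $\beta\to0$, $s\to0$.

Fix two rational points. Let $x,y$ be the lexicographically least points of the filled clusters containing them. Points of this kind are dense in $X$. Put $T_n=d_{\eps_n}(x,y)$ and $T_n'=d_{\eps_n'}(x,y)$, and let $(T,T')$ be their limit in law. All $\beta$-geodesics below run from $x$ to $y$ and refer to the mesh $\eps_n$.

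\step{2}{Useful points}
Put $b=\tfrac14c\rho\min_{\sigma\in\Sigma}\sigma^{\theta-1}$, with $c$ as in Lemma~\ref{lem:local}. Call $z\in s\Z^2$ \emph{useful} if every $\beta$-geodesic has a subpath in $B(z,2s)$ of some duration $\Delta\ge bs^\theta$ whose endpoints are at $d_{\eps_n'}$-distance at most $m_+\Delta$.

Let $N$ be the number of useful points in a large fixed disk. Take a $\beta$-geodesic, and choose $cN$ useful points whose disks are disjoint. Use the definition on the corresponding subpaths, and the bound $d_{\eps_n'}\le C_*d_{\eps_n}+o(1)$ on the gaps. This gives
\begin{equation}\label{eq:useful}
C_*T_n-T_n'\ge c\,(C_*-m_+)\,b\,s^\theta N-o(1),
\end{equation}
where the error tends to $0$ in probability as $n\to\infty$ and then $\beta\to0$.

\step{3}{Making a point useful}
Let $\Lambda^z$ be obtained by deleting the loops of diameter more than $\sigma s$ from the clusters contained in $B(z,2s)$. Let $T_n^z,T_n'^{\,z}$ be the corresponding distances. We may assume that the filled clusters defining $x$ and $y$ have diameter more than $4s$, so these points are unchanged.

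Suppose that the rescaled event of Lemma~\ref{lem:local} holds at $z$, that $|z-x|,|z-y|>3s$, and that a $\beta$-geodesic of the original soup meets $B(z,s)$. We claim that $z$ is useful for $\Lambda^z$.

The original $\beta$-geodesic has a subpath in $B(z,3s/2)$ with endpoints at distance $s/4$. Being buried, this subpath lies in the carpet of a single fresh domain. By (a), (b) and \eqref{eq:geod},
\begin{equation}\label{eq:drop}
T_n^z\le T_n-3as^\theta+O(\beta).
\end{equation}

Let $P$ be a $\beta$-geodesic for $\Lambda^z$, and suppose that it avoids $B(z,(2-\eta)s)$. By (c), the original filled clusters which it meets are small and close to $\partial B(z,2s)$. Go around them, and apply Lemma~\ref{lem:replace} at scale $\eta_2s$ to the portions near this circle. By (c) again, $T_n\le T_n^z+as^\theta+O(\beta)$, contradicting \eqref{eq:drop}.

So $P$ has a subpath of diameter at least $\eta s/2$ in a fresh domain $V$. Suppose that this subpath stays within $10\rho s$ of $\partial V$, and consider the piece given by (d). By \eqref{eq:geod} its duration is at most $M_0\nu s^\theta+3\beta$. By (e), its successive steps have total duration at least $4M_0\nu s^\theta-O(\beta)$. This is impossible for small $\beta$.

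Hence $P$ has a point $w$ with $B(w,10\rho s)\subset V$. Apply (e) to the subpath from $w$ to $\partial B(w,\rho s)$. The connecting path in (e) lies in $V$, so it is free for $\Lambda^z$. This proves the claim.

\step{4}{Counting}
By (F3), the law of $\Lambda^z$ is obtained by conditioning the soups in the fresh domains to have no loop of diameter more than $\sigma s$. Hence
\[
\p[\Lambda^1\in\cdot\,]\ge p\,\p[\Lambda^z\in\cdot\,],
\]
where $p>0$ is the probability that $\Lambda_B$ has no loop of diameter more than $\min\Sigma$.

The modification changes the distances very little. Indeed, in any path for $\Lambda^z$ we can reconnect the first and last visits to $\ol{B(z,2s)}$ within the original carpet. By the equicontinuity of $d_\eps$, the differences $T_n-T_n^z$ and $T_n'-T_n'^{\,z}$ tend to $0$ in probability in our order of limits, uniformly over $z$ in the large disk.

Let $g\ge0$ be continuous with compact support in $(0,\infty)^2$. Then
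\[
\E[g(T_n,T_n')\,s^\theta N]\ge p\,s^\theta\sum_z\E\big[g(T_n^z,T_n'^{\,z})\,\mathbf 1\{z\text{ is useful for }\Lambda^z\}\big].
\]
By \eqref{eq:compare}, an original $\beta$-geodesic $P$ has $\#Z_s(P)\ge cT_ns^{-\theta}$ with high probability. By the choice of $\eta_1$, Step~3 applies to at least half of these points, apart from $O(1)$ points near $x$ and $y$. Combine this with \eqref{eq:useful}, take the limits, and let the large disk grow. We obtain
\[
\E[g(T,T')(C_*T-T')]\ge c_1\E[g(T,T')\,T],
\]
where $c_1>0$ depends on neither $g$ nor the rational points. So $T'\le(C_*-c_1)T$ a.s. By density, $d'\le(C_*-c_1)d$, contradicting the minimality of $C_*$. Therefore $C_*C_*'=1$. \qed

\section{Exact normalization and conformal covariance}\label{sec:final}

It remains to remove the undetermined constant and to pass from $\Lambda^1$ to other soups. Both tasks use the comparison in Section~\ref{sec:large}.

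First we normalize. Choose the two rational points above so far apart that $\p[x=y]<1/2$. Put $T_\eps=d_\eps(x,y)$, and define $a(\eps)$ by $\E\exp(-T_\eps/a(\eps))=3/4$. Tightness and positive definiteness give $c\le a(\eps)\le C$. In Proposition~\ref{prop:unique} we must have $m=\lim a(\eps_n')/a(\eps_n)$. Hence $d_\eps/a(\eps)$ is Cauchy in probability, locally uniformly on $X\times X$.

The same holds on $X^\delta$ for every $\delta\le1$, with the same $a(\eps)$. To see this, condition $\Lambda^1$ to have no loop of diameter more than $\delta$ meeting a large disk, and use Lemma~\ref{lem:small} and \eqref{eq:linear} to localize distances.

\subsection{Adding the large loops}\label{sec:large}

\begin{lemma}\label{lem:transfer}
Let $D$ be bounded, $U\Subset D$ and $\eta>0$. With probability tending to $1$ as $\eps,\eps',\beta\to0$, the following holds for $\Lambda_D$. Let $P\subset U$ be a free $\beta$-unit path for mesh $\eps$, of duration $T\le1/\eta$, which is part of a free path of diameter at least $\eta$. Then its endpoints are joined by a free path $P'$ within distance $\eta$ of $P$ such that
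\[
\ell_{\eps'}(P')\le\frac{a(\eps')}{a(\eps)}\,T+\eta.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:max}, we may assume that the diameter of $P$ is bounded below. Choose $\delta$ so small that, with high probability, every such $P$ lies in $X^\delta$. Let $K$ be the union of the loops of $\Lambda_D$ of diameter more than $\delta$. We first show that little of $P$ is close to $K$.

\step{1}{Free paths move away from the excursions}
Under $\p_*$, there is a.s.\ a $\gamma>0$ such that each free path in $\ol{B(0,2)}$ of diameter at least $1$ has a point at distance at least $\gamma$ from the excursions.

To see this, note that the components of the complement of the excursions in $B(0,20)$ have locally connected boundaries, and only finitely many have diameter at least $1$. Suppose that a sequence of paths violates the claim. We may take them all in one component, with Riemann map $\varphi$ continuous on $\ol\D$. Their preimages accumulate on an arc of $\partial\D$. So the paths accumulate at $\varphi(\zeta)$ for some $\zeta$ with rational argument. But each such point in $B(0,20)$ is surrounded by arbitrarily small loops of the independent soup $\Lambda_{B(0,30)}$, a contradiction.

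By Proposition~\ref{prop:pos}, we can therefore choose $L$ and then $a'>0$ so that the following local event has probability as close to $1$ as we wish. Each free path in $\ol{B(0,2)}$ of diameter at least $1$ has a subpath of cost at least $a'$ at distance at least $10/L$ from the excursions.

\step{2}{A scale at which few points are near $K$}
Put $r_j=L^{-j}$, with $j$ large. Let $n_j$ be the number of $z\in Z_{r_j}(P)$ within $7r_j$ of $K$ at which the rescaled event holds. Each of them provides a subpath of cost at least $a'r_j^\theta$ in $\{10r_{j+1}\le\dist(\cdot,K)\le9r_j\}$. These zones are separated from one another. So over any fixed finite range of $j$, for small $\eps$,
\[
\sum_jn_jr_j^\theta\le C(T+\beta)/a'.
\]
If the range is long, then $n_jr_j^\theta$ is small for some $j$ in it. Put $r=r_j$.

The event fails at only a small fraction of $Z_r(P)$, and $\#Z_r(P)\le C(T+\beta)r^{-\theta}$. Thus $r^\theta$ times the number of $z\in Z_r(P)$ within $7r$ of $K$ is as small as we wish. By \eqref{eq:compare} and the Cauchy--Schwarz inequality, we can arrange that $2\sum Y_{\eps'}(z,r)\le\eta/2$, the sum being over these $z$.

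\step{3}{Replacing the path}
Cut $P$ into pieces of a small fixed duration $h$. By Proposition~\ref{prop:pos}, we can choose $h$ so that, with high probability, paths in $X^\delta$ near $U$ of cost $O(h)$ have diameter at most $r$, for both meshes.

Consider a piece which starts at distance at least $5r$ from $K$. By the convergence on $X^\delta$, its endpoints are joined by a path buried in $X^\delta$ whose $\ell_{\eps'}$-cost is at most $a(\eps')/a(\eps)$ times the duration of the piece, plus $o(1)$. This path avoids $K$, so it is free. The other pieces lie within $6r$ of $K$, and Lemma~\ref{lem:replace} replaces them at total cost at most $\eta/2$. The number of pieces is bounded, so the errors $o(1)$ are negligible.
\end{proof}

\subsection{The normalization converges}

\begin{proposition}\label{prop:norm}
The function $a(\eps)$ has a limit in $(0,\infty)$ as $\eps\to0$.
\end{proposition}
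\begin{proof}
Fix $\gamma>0$. Choose a small $\eta_1$, and then $a'>0$ so that, with $\p_*$-probability at least $1-\eta_1$, every $(0,1)$-crossing costs more than $2a'$. Choose $\eps_0\le a'$ so that, whenever $\eps,\eps',\beta\le\eps_0$, the conclusion of Lemma~\ref{lem:transfer} holds in $B(0,10)$ with $\eta=a'\eta_1$ and with probability at least $1-\eta_1$. We use that lemma to pass from mesh $\eps'$ to mesh $\eps$. Call $z\in s\Z^2$ \emph{good} if both events hold after rescaling $B(z,s)$ to $\D$.

Fix $\eps\le\eps_0$, let $s$ be small, and then let $\eps'$ be very small. Take an $\eps_0s^\theta$-geodesic $P$ from $x$ to $y$ in $X$ for the mesh $s\eps'$. Cut it into pieces of duration $a's^\theta$.

A piece which meets $B(z,s)$ for a good $z$ stays in $B(z,2s)$. We replace it at mesh $s\eps$, at a cost of at most $a(\eps)/a(\eps')+\eta_1$ times $a's^\theta$. To the remaining pieces we apply Lemma~\ref{lem:replace}. Only points $z\in Z_s(P)$ which are not good enter the resulting sum. By Lemmas~\ref{lem:mix} and~\ref{lem:animal}, \eqref{eq:compare}, and the Cauchy--Schwarz inequality, this sum is at most $\gamma T_{s\eps'}/2$ if $\eta_1$ is small enough. Thus, with probability close to $1$,
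\[
T_{s\eps}\le\Big(\frac{a(\eps)}{a(\eps')}+\gamma\Big)T_{s\eps'}+o_s(1).
\]

Now $T_\eps/a(\eps)$ converges in probability to a variable which is positive with probability more than $1/2$. So for all small $s$, and then all small $\eps'$,
\[
a(s\eps)\le\Big(\frac{a(\eps)}{a(\eps')}+2\gamma\Big)a(s\eps').
\]
As $a$ is bounded above and below, there are arbitrarily small $\eps'$ with $a(s\eps')\le(1+\gamma)a(\eps')$. Hence $\limsup_{t\to0}a(t)\le a(\eps)+C\gamma$ for every $\eps\le\eps_0$. It follows that $\limsup a\le\liminf a$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
\step{1}{The disk}
Let $\Upsilon$ be the carpet of $\Lambda_\D$, and take disks $U\Subset U'\Subset\D$. Let $b_\eps$ be the minimum of $1$ and the least cost of a path in $\Upsilon$ from $\ol U$ to $\partial U'$. Both $b_\eps$ and the restriction of $\min(d_\eps,b_\eps)$ to $\Upsilon\cap\ol U$ are computed using paths in $\ol{U'}$.

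By Lemmas~\ref{lem:unit} and~\ref{lem:transfer} and Proposition~\ref{prop:norm}, passing from a small mesh to another small mesh increases these quantities by at most $o(1)$ in probability. By symmetry they are Cauchy in probability. The limit of $b_\eps$ is positive, so $d_\eps$ converges near the diagonal. The limit is continuous, positive off the diagonal, and locally geodesic. Let $\Fd_\D$ be the length metric which it induces. It agrees with the limit near the diagonal, and is determined by $\Upsilon$ because each $d_\eps$ is.

\step{2}{Conformal images}
Any sequence of meshes tending to $0$ has a subsequence $\eps_n$ along which the convergence of Step~1 holds a.s.\ for the meshes $u\eps_n$, simultaneously for all rational $u>0$. The rest of the argument is deterministic. Let $\varphi$ be conformal in a neighborhood of $\Upsilon\cap\D$. Fix $w\in\Upsilon\cap\D$, $\gamma>0$, and rational numbers $u_-<|\varphi'(w)|^{-1}<u_+$.

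If $P$ lies in a small enough neighborhood of $w$, then the preimage of the $\eps$-neighborhood of $\varphi(P)$ lies between the $u_-\eps$- and $u_+\eps$-neighborhoods of $P$. Changing variables,
\[
(1-\gamma)|\varphi'(w)|^2u_-^{2-\theta}\,\ell_{u_-\eps}(P)\le\ell_\eps(\varphi(P))\le(1+\gamma)|\varphi'(w)|^2u_+^{2-\theta}\,\ell_{u_+\eps}(P).
\]
It follows that the approximations on the image are locally equicontinuous, and that near-optimal paths between nearby points stay nearby. Moreover, any subsequential limit $d'$ satisfies
\[
d'(\varphi(x),\varphi(y))=(1+o(1))\,|\varphi'(w)|^\theta\,\Fd_\D(x,y)\qquad\text{as }x,y\to w.
\]
By Lemma~\ref{lem:unit}, $d'$ is locally geodesic. So near the diagonal it equals the length metric obtained by weighting $\Fd_\D$-length by $|\varphi'|^\theta$. Taking $\varphi$ to be a Riemann map proves (i), and the chain rule proves (ii).
\end{proof}

Step~2 applies equally to a random $\varphi$ which depends on the carpet. We use this to reach the boundary.

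\begin{proof}[Proof of Theorem~\ref{thm:main}]
\step{1}{Convergence}
Consider the whole-plane nested $\CLE_\kappa$. By \cite[Theorem~1]{KW}, its law is invariant under $\iota(z)=1/z$ for every $\kappa\in(8/3,4]$. Let $\gamma_{-1}$ be the outermost loop around $0$ contained in $\D$, and let $\gamma_0,\gamma_1$ be the next two loops around $0$. Let $\psi$ map the interior of $\gamma_{-1}$ conformally onto $\D$, with $\psi(0)=0$ and $\psi'(0)>0$. We can realize $\CL$ as $\psi(\gamma_0)$, and $\Upsilon$ as the image under $\psi$ of the carpet $\Upsilon_0$ inside $\gamma_0$.

The set $\iota(\Upsilon_0)$ is the carpet inside $\iota(\gamma_1)$ for the inverted ensemble, and $\iota(\gamma_0)$ is one of its inner loops. Theorem~\ref{thm:cov} applies to the carpet inside each of the countably many loops around $0$, in either ensemble. Applying $\psi$ gives convergence near the diagonal on $\Upsilon\setminus\CL$. Applying $\psi\circ\iota$ gives it on $\Upsilon\setminus\psi(\gamma_1)$.

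These two relatively open sets cover the compact connected set $\Upsilon$. Hence $d_\eps$ is tight for uniform convergence on $\Upsilon\times\Upsilon$. By Lemma~\ref{lem:unit}, each subsequential limit is geodesic, so it is determined by its values near the diagonal. This proves (i).

For (iii), use \eqref{eq:max} with $q(\eps,r)\asymp r^\theta$ and large $p$, and sum over dyadic $r$. This gives the bound on compact subsets of $\D$ for the carpet of $\Lambda_\D$. It transfers to $\Upsilon$ through the same conformal maps.

\step{2}{The median}
To prove (ii), it suffices to show that $S=\sup_{z,w\in\CL}\Fd(z,w)\in(0,\infty)$ has a unique median. Fix $\lambda\in(0,1)$. We claim that the law of $\lambda\CL$ is absolutely continuous with respect to that of $\CL$.

Realize $\lambda\CL$ as the boundary of the filled cluster around $0$ in $\Lambda_{\lambda\D}$. Add the loops of $\Lambda_\D\setminus\Lambda_{\lambda\D}$ of diameter at most $\delta$. For fixed $\delta$, the resulting soup is $\Lambda_\D$ conditioned on an event of positive probability. By (F1), the clusters of $\Lambda_{\lambda\D}$ touched by the added loops are uniformly small as $\delta\to0$. By Lemma~\ref{lem:small}, so are the new clusters. So a.s., for all small $\delta$, the filled cluster around $0$ is unchanged. This proves the claim.

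By scale covariance, the law of $\lambda^\theta S$ is therefore absolutely continuous with respect to that of $S$. So the support of $S$ contains $(0,u]$ whenever it contains $u$. It has no gap, and the median is unique.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).
\bibitem{BCL} T.~van de Brug, F.~Camia, and M.~Lis. Random walk loop soups and conformal loop ensembles. \emph{Probab. Theory Related Fields} 166 (2016).
\bibitem{GM} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).
\bibitem{KKMT} E.~Kammerer, K.~Kavvadias, J.~Miller, and Y.~Tian. The conformally invariant metric on $\CLE_4$ I--III. arXiv:2609.04138, 2609.04139, 2609.04140.
\bibitem{KW} A.~Kemppainen and W.~Werner. The nested simple conformal loop ensembles in the Riemann sphere. \emph{Probab. Theory Related Fields} 165 (2016).
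\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.
\bibitem{LW} G.~F. Lawler and W.~Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128 (2004).
\bibitem{Mak} N.~G. Makarov. On the distortion of boundary sets under conformal mappings. \emph{Proc. London Math. Soc.} 51 (1985).
\bibitem{Mar} J.~B. Martin. Linear growth for greedy lattice animals. \emph{Stochastic Process. Appl.} 98 (2002).
\bibitem{M} J.~Miller. Tightness of approximations to the chemical distance metric for simple conformal loop ensembles. arXiv:2112.08335.
\bibitem{MT} J.~Miller and Y.~Tian. Existence and uniqueness of the conformally covariant geodesic metric on simple conformal loop ensemble carpets. arXiv:2511.16208.
\bibitem{MY} J.~Miller and Y.~Yuan. Existence and uniqueness of the conformally covariant geodesic metric on non-simple conformal loop ensemble gaskets. arXiv:2508.10470.
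\bibitem{P} C.~Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.
\bibitem{QW1} W.~Qian and W.~Werner. Decomposition of Brownian loop-soup clusters. \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{QW2} W.~Qian and W.~Werner. The law of a point process of Brownian excursions in a domain is determined by the law of its trace. arXiv:1802.02491.
\bibitem{S} S.~Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147 (2009).
\bibitem{SW} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176 (2012).
\bibitem{Wh1} G.~T. Whyburn. \emph{Analytic Topology}. American Mathematical Society, 1942.
\bibitem{Wh2} G.~T. Whyburn. Topological characterization of the Sierpi\'nski curve. \emph{Fund. Math.} 45 (1958).
\end{thebibliography}

\end{document}
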